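\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate,geometry,hyperref}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\Norm}{\mathsf{N}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fl}{\mathfrak l}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{prop}[Th]{Proposition}
\newtheorem{lthm}{Theorem}
\renewcommand{\thelthm}{\Alph{lthm}}
\theoremstyle{definition}
\newtheorem{definition}[Th]{Definition}
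\numberwithin{equation}{section}

\begin{document}
\title[]{On the distribution of the $p$-ranks of class groups of certain Galois extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be any odd prime, and let $N$ run through the squarefree integers whose prime factors are all $1 \pmod p$.
We determine the limiting distribution of the $p$-ranks of the class groups of $\QQ(\zeta_p,N^{1/p})$ and $\QQ(N^{1/p})$, once the contribution of genus theory is subtracted.
More precisely, we show that the Galois module structure of the first class group modulo $p$ follows an explicit Markov chain.
For $p\geq 5$, its rank equals $(p-1)(\omega(N)-\frac12)$ with density $\prod_{i\geq1}(1-p^{-i})^{(p-1)/2}$.
The excess over this value approaches a Poisson law of mean $\frac12$ as $p$ grows.
The results are unconditional and include the irregular primes.
\end{abstract}

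\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsubsection*{\sc{Background and motivation}}
Fix an odd prime $p$, and put $K=\QQ(\zeta_p)$, $F=\QQ(N^{1/p})$ and $L=KF$.
For a prime $N\equiv 1\pmod p$, the $p$-rank of $\Cl(F)$ was linked to the Eisenstein ideal by F.~Calegari--M.~Emerton \cite{CE} and to cup products by K.~Schaefer--E.~Stubley \cite{SS}.
The Galois closure $L$ was taken up by U.~Asarhasa, R.~Gambheera, D.~Kundu, E.~Nunez Lon-wo and A.~Sheth \cite{AGKNS}.
For regular $p$ they show that
\[
\frac{p-1}{2}\leq \rk_p(\Cl(L))\leq (p-1)(p-2).
\]
They also describe the Galois module $\Cl(L)\otimes\Fp$ by Selmer groups, and ask how the $p$-rank is distributed.
They answer this question for $p=3$ and $N\equiv 4,7\pmod 9$.

Because $p$ divides $[L:\QQ]$, the question lies outside the Cohen--Lenstra--Martinet heuristics.
Such questions go back to F.~Gerth, who computed densities of $3$-ranks of pure cubic fields \cite{Ger86} and made a conjecture for cyclic fields of degree $p$ \cite{Ger87}.
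That conjecture was settled through the work of A.~Smith \cite{Smi17,Smi22} and P.~Koymans--C.~Pagano \cite{KP18}.
Their theorems do not apply to $L/K$.
The base field contains $\zeta_p$, and the ramified primes come in complete Galois orbits, so they cannot be varied independently.
To our knowledge, the literature contains no distribution theorem for $\rk_p(\Cl(L))$ with $p\geq5$.

\subsubsection*{\sc{Our results and proof techniques}}
We find the distribution for every odd $p$.
We keep the congruence condition on the ramified primes, but we allow more than one of them; the case of prime $N$ is not settled here.
Let $\cN$ be the set of squarefree $N>1$ all of whose prime factors are $1\pmod p$.
Densities are natural densities relative to $\cN$.
Put $r=\omega(N)$, and put $t=1$ if $N\equiv1\pmod{p^2}$ and $t=0$ otherwise.

Let $\chi$ be the mod $p$ cyclotomic character.
As in \cite[Section~4]{AGKNS}, there is a decomposition
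\[
\Cl(L)\otimes\Fp\cong\bigoplus_{i=0}^{p-1}\ \bigoplus_{j\in\ZZ/(p-1)}(A^{i,j})^{m_{ij}}
\]
of $\Gal(L/\QQ)$-modules.
Here $A^{i,j}$ is indecomposable, with composition factors $\chi^j,\chi^{j+1},\dots,\chi^{j+i}$ from top to bottom.
The multiplicities carry the same information as the numbers $d_k^j=\sum_{i\geq k-1}m_{ij}$ for $1\leq k\leq p$.
Taking dimensions, and then $\Gal(L/F)$-invariants, gives
\begin{equation}\label{ranks}
\rk_p(\Cl(L))=\sum_{k,j}d_k^j,\qquad \rk_p(\Cl(F))=\sum_k d_k^{1-k}.
\end{equation}

\subsubsection*{\underline{\emph{The random model}}}
All gradings are by $\ZZ/(p-1)$.

\begin{definition}
Let $D\subseteq E$ be graded $\Fp$-spaces.
A \emph{$k$-pairing} is a bilinear map $P:D\times E\to\Fp$ such that $P(D^j,E^{j'})=0$ unless $j+j'+k\equiv2\pmod{p-1}$, and $P(x,x')=(-1)^{k-1}P(x',x)$ for all $x,x'\in D$.
\end{definition}

The two kernels of a $k$-pairing are graded, and the left one lies in the right one.
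Let $J=\{0\}\cup\{3,5,\dots,p-2\}$, so that $\ZZ/(p-1)$ is the disjoint union of $J$ and $1-J$.
Put $t_0=t$, and $t_j=0$ for $j\neq0$.
Write $\eta_a=\prod_{i=1}^a(1-p^{-i})$.
Consider the following process.
\begin{enumerate}[(1)]
\item Take $t=1$ with probability $1/p$, and $t=0$ otherwise.
\item Independently for each $j\in J$, choose an integer $a_j\geq0$ with
\[
\PP(a_j=a)=p^{-a(a+t_j)}\frac{\eta_\infty}{\eta_a\,\eta_{a+t_j}}.
\]
Put $a_j'=a_j$ with probability $p^{-a_j}$, and $a'_j=a_j-1$ otherwise.
Take graded spaces $D_2\subseteq E_2$ with
\[
\dim D_2^j=a_j+t_j,\quad \dim E_2^j=a'_j+1+t_j,\quad \dim D_2^{1-j}=a_j',\quad \dim E_2^{1-j}=a_j.
\]
\item For $k=2,\dots,p-2$ in turn, choose a uniformly random $k$-pairing on $D_k\times E_k$.
Call its left and right kernels $D_{k+1}$ and $E_{k+1}$.
\end{enumerate}
Let $\nu$ be the resulting law of $\bigl(t,(\dim D_k^j)_{2\leq k\leq p-1,\,j}\bigr)$.

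\subsubsection*{\underline{\emph{The distribution}}}

\begin{lthm}\label{thmA}
Let $p$ be an odd prime.
For a set of $N\in\cN$ of density one, all $d_p^j$ vanish and
\begin{equation}\label{genus}
d_1^j=r,\qquad d_1^{1-j}=r-1-t_j\qquad(j\in J).
\end{equation}
As $N$ varies over $\cN$, the tuple $\bigl(t,(d_k^j)_{2\leq k\leq p-1,\,j}\bigr)$ has limiting distribution $\nu$.

If $N$ varies instead over the elements of $\cN$ with exactly $r$ prime factors, the same assertions hold for upper and lower densities, up to an error which tends to $0$ as $r\to\infty$.
\end{lthm}

Define the excess $\ex(N)=\rk_p(\Cl(L))-(p-1)\left(\omega(N)-\frac12\right)$.
For prime $N$ the quantity subtracted is the lower bound $\frac{p-1}{2}$ above.

\begin{lthm}\label{thmB}
On $\cN$, the functions $\ex(N)$ and $\rk_p(\Cl(F))-\omega(N)$ have a joint limiting distribution.
It is the law under $\nu$ of
\[
-t+\sum_{k=2}^{p-1}\dim D_k\qquad\text{and}\qquad\sum_{k=2}^{p-1}\dim D_k^{1-k}.
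\]
In particular:
\begin{enumerate}[\textup{(}i\textup{)}]
\item if $p\geq5$, then $\ex(N)=0$ with density $\eta_\infty^{(p-1)/2}$;
\item the limiting law of $\ex(N)$ is within $O(1/p)$ in total variation of the Poisson law of mean $\frac12$, with an absolute implied constant;
\item if $p=5$, then among $N\not\equiv1\pmod{25}$ the values $\ex(N)=0,1,2$ have densities
\[
\eta_\infty^2=0.578\ldots,\qquad 0,\qquad \tfrac{11}{25}\eta_\infty^2=0.254\ldots.
\]
\end{enumerate}
\end{lthm}

The answer does not depend on whether $p$ is regular.

\subsubsection*{\underline{\emph{The method}}}
The numbers $d_k^j$ are dimensions of kernels of successive Artin pairings, and global reciprocity shows that these are $k$-pairings.
Symmetries of this type in the presence of roots of unity are studied by A.~Morgan--A.~Smith \cite{MS}.
The task is to show that there is no other constraint.

We follow Smith's idea \cite{Smi17} of varying $k+1$ prime factors of $N$ and summing the $k$-th pairing over a cube.
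Repeated Cauchy--Schwarz was brought into this subject by Koymans--Smith \cite{KS}.
It is applied to higher cubes by Koymans--Pagano--Shusterman \cite{KPS}, who credit that extension to Smith; see also \cite[Appendix~A]{TS}.
Our Lemma~\ref{cube reciprocity} is an analogue of the higher R\'edei reciprocity law of Koymans--Pagano \cite{KP20}.
We write the pairings through Fox derivatives, as M.~Morishita does for cyclic fields \cite{Mor}.

Two further points let us handle the conjugate primes.
First, we use a single presentation for all the radicands being compared.
Then each symbol that we cannot estimate, including every symbol between conjugate primes, omits one of the variables, and Cauchy--Schwarz removes it.
Second, the entries of the first pairing which remain unknown are too few to affect its kernels.
This second step also absorbs the class group of $K$.

\subsubsection*{\sc{Future Directions}}
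When $N$ is prime, all symbols between its prime divisors in $K$ are symbols between conjugates, so our estimate gives no information.
It would also be interesting to treat the whole $p$-Sylow subgroup of $\Cl(L)$.
Our proof of the symmetry stops at $k=p-2$, so the model may have to change beyond that point.

\subsubsection*{\sc{Organization}}
Section~\ref{sec: prelim} reduces the problem to products of sets of primes.
Section~\ref{sec: artin} constructs the pairings, and Section~\ref{sec: fox} proves the main estimate.
The theorems are proved in Section~\ref{sec: dist}.

\section{Preliminaries}\label{sec: prelim}

Implied constants may depend on $p$, except in Theorem~\ref{thmB}(ii).
Put $\Delta=\Gal(K/\QQ)$, $\fp=(1-\zeta_p)$, and $e(x)=\exp(2\pi ix/p)$ for $x\in\Fp$.
We identify $\mu_p$ with $\Fp$ and write $b_\alpha:G_K\to\Fp$ for the Kummer character of $\alpha\in K^\times$.

Let $\fq$ be a prime of $K$ above a prime $q\equiv1\pmod p$.
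The maximal pro-$p$ quotient of $G_{K_\fq}$ has an inertia generator $\tau_\fq$ and a Frobenius $\Fr_\fq$, with the single relation $\Fr_\fq\tau_\fq\Fr_\fq^{-1}=\tau_\fq^q$.
We normalize $\tau_\fq$ by $b_q(\tau_\fq)=1$.
For local characters $\beta,\beta'$ with values in $\Fp$, the tame symbol formula reads
\begin{equation}\label{tame}
\inv_\fq(\beta\cup\beta')=\beta(\tau_\fq)\beta'(\Fr_\fq)-\beta(\Fr_\fq)\beta'(\tau_\fq),
\end{equation}
after a choice of sign that is independent of $\fq$.

For $N\in\cN$, the primes dividing $N$ are totally ramified in $L/K$.
The completion of $L$ above $\fp$ is $K_\fp$ if $t=1$, and is the ramified extension $K_\fp((1+p)^{1/p})$ if $t=0$; compare \cite[Lemma~2.2]{AGKNS}.
No other prime ramifies.

\begin{definition}
Let $h\geq\sqrt r$.
A \emph{box} is an increasing sequence $X_1,\dots,X_r$ of disjoint non-empty sets of primes $\equiv1\pmod p$ with the following properties, where $\lambda_i=\log\log\min X_i$.
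\begin{enumerate}[(a)]
\item Each index $i$ is small or large.
\emph{Small} means that $X_i$ is a single prime and $\lambda_i\leq h$.
\emph{Large} means that $X_i$ consists of all primes $\equiv1\pmod p$ in an interval $(y,(1+e^{-2h^2})y]$ with $\log\log y\geq h$.
\item Each interval of length $h$ contains at most $10p\sqrt r$ of the $\lambda_i$.
\end{enumerate}
\end{definition}

Given a box, choose $\fq_i$ uniformly and independently among the primes of $K$ above $X_i$.
Let $N_i$ be the norm of $\fq_i$, and put $N=\prod N_i$.
A \emph{label} is a pair $u=(i,\delta)$ with $\delta\in\Delta$.
It stands for the prime $\delta\fq_i$, and we write $\tau_u$ and $\Fr_u$ accordingly.
The group $\Delta$ acts on labels.

In statements about boxes, $o(1)$ is uniform as $r\to\infty$.
A quantity is \emph{negligible} if it is $O_A(\exp(-h^A))$ for every $A$.
Since $r\leq h^2$, it stays negligible after multiplication by $\exp(r^{O(1)})$.

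\begin{Lemma}\label{boxes}
As $X\to\infty$, the set $\cN\cap[1,X]$ differs by a proportion tending to $0$ from a disjoint union of boxes with $r\gg\log\log X$.
For fixed $r$, its subset defined by $\omega(N)=r$ is approximated in the same sense by boxes with $r$ indices.
\end{Lemma}

\begin{proof}
Take $h^2=\log\log X$ and $\varepsilon=e^{-2h^2}=(\log X)^{-2}$.
Cut $(\exp(e^h),\infty)$ into intervals of ratio $1+\varepsilon$.
By the Selberg--Delange method, the two sets in the statement have sizes asymptotic to positive multiples of $X(\log X)^{1/(p-1)-1}$ and $Xh^{2r-2}/\log X$ respectively.
Only $O(X\varepsilon h^2)$ integers up to $X$ have two prime factors in one of our intervals, and we discard them.
Each remaining $N$ lies in a unique product set of shape (a).
If $r\leq h^2$, this product set lies below $(1+\varepsilon)^{r}X\sim X$.
It remains to check the size of $r$ and condition (b) for almost all $N$.

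\underline{Case 1: all of $\cN$.}
Let $g$ be multiplicative and supported on squarefree integers, with $0\leq g(q)\leq2$ at primes.
Then $\sum_{n\leq X}g(n)\ll \frac{X}{\log X}\prod_{q\leq X}(1+g(q)/q)$; see \cite[Theorem~01]{HT}.
Let $Q$ be a set of primes $q\leq X$ with $q\equiv1\pmod p$, and let $z\in\{\frac12,2\}$.
It follows that the mean of $z^{\#\{q\in Q\,:\,q\mid N\}}$ is $\ll\exp\bigl((z-1)\sum_{q\in Q}1/q\bigr)$.
By Markov's inequality, almost all $N$ have $h^2/2p\leq r\leq h^2$.
Likewise, the proportion of $N$ having more than $2h$ prime factors with $\log\log q\in(mh,(m+1)h]$ is $\ll e^{h/2}4^{-h}$.
Summing over $0\leq m\leq h$ gives (b).

\underline{Case 2: fixed $r$.}
Let $n$ be the product of the $r-1$ smallest prime factors.
There are $O_r(X/(n\log X))$ choices for the largest one.
The sum of $1/n$ over those $n$ with two prime factors whose double logarithms differ by at most $2h$ is $O_r(h^{2r-3})$.
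This gives (b) for almost all $N$.
\end{proof}

\begin{Lemma}\label{cheb}
Let $i$ be a large index.
Let $M/K$ be a Galois $p$-extension of bounded degree, ramified only above $p$ and above $O(r)$ primes taken from sets $X_{i'}$ with $\lambda_{i'}\leq\lambda_i-h$.
Then the Frobenius class of $\fq_i$ in $\Gal(M/K)$ is equidistributed, with negligible error.
Moreover, $|X_i|^{-1}$ is negligible.
\end{Lemma}

\begin{proof}
Let $d_M$ be the absolute discriminant, so that $\log d_M\ll re^{\lambda_i-h}$.
For bounded degree and $\log x\gg\log d_M$, \cite[Theorem~1.1]{TZ} states that the number of primes of norm at most $x$ with Frobenius in a class $\mathcal C$ is
\[
\frac{|\mathcal C|}{[M:K]}\bigl(\mathrm{Li}(x)-\theta\,\mathrm{Li}(x^{\beta})\bigr)\Bigl(1+O\bigl(e^{-c\log x/\log d_M}+e^{-c\sqrt{\log x}}\bigr)\Bigr).
\]
Here $|\theta|\leq1$, and $\beta$ is the possible exceptional zero of $\zeta_M$.
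By \cite[Lemma~8]{Sta}, a real zero of $\zeta_M$ within $(4[M:\QQ]!\log d_M)^{-1}$ of $1$ is a zero of the zeta function of a quadratic subfield.
The only quadratic subfield of $M$ is that of $K$, so $1-\beta\gg1/\log d_M$.
At both ends of the interval defining $X_i$, the relative error is therefore $O(\exp(-c'e^{h/2}))$.
This remains negligible after division by $e^{-2h^2}$.
Primes of degree greater than one contribute negligibly.
The last assertion follows from the case $M=K$.
\end{proof}

Let $N_{\rm sm}$ be the product of the $N_i$ with $i$ small.
We shall use the following condition.
\begin{enumerate}
\item[(H)] If $\alpha\in K^\times$ has valuation divisible by $p$ at all primes not dividing $pN_{\rm sm}$, and is a $p$-th power in $K_\fq$ for all $\fq\mid N/N_{\rm sm}$, then $\alpha\in K^{\times p}$.
\end{enumerate}

\begin{Lemma}\label{H}
In a box, \textup{(H)} holds with probability $1-o(1)$, and $t=1$ with probability $1/p+o(1)$.
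\end{Lemma}

\begin{proof}
There are $p^{O(\sqrt r)}$ classes $\alpha\in K^\times/K^{\times p}$ satisfying the valuation condition.
Fix a non-trivial one.
By Lemma~\ref{cheb}, each of the $r-O(\sqrt r)$ primes $\fq_i$ with $\lambda_i\geq2h$ splits in $K(\alpha^{1/p})$ with probability at most $\frac12$.
So (H) fails with probability at most $2^{-r+O(\sqrt r)}$.
For the second assertion, apply Lemma~\ref{cheb} to $\QQ(\zeta_{p^2})$ and $i=r$.
\end{proof}

\section{\texorpdfstring{$p$-rank of the class group of $L$ via Artin pairings}{p-rank of the class group of L via Artin pairings}}\label{sec: artin}

In this section we construct the arithmetic counterparts of the spaces $D_k$ and $E_k$ of the model.

\subsection{The pairings and their symmetry}
Put $b=b_N$ and $C=\Cl(L)\otimes\Fp$, and identify $\Delta$ with $\Gal(L/F)$.
Let $\sigma$ be the generator of $G=\Gal(L/K)$ with $b(\sigma)=1$.
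Let $T\in\Fp[G]$ be the logarithm of $\sigma$, truncated in degree $p-1$.
Then
\[
\Fp[G]=\Fp[T]/(T^p),\qquad \sigma^a=\sum_{m<p}\frac{(aT)^m}{m!},\qquad \delta T\delta^{-1}=\chi(\delta)T.
\]
Write $R_k=\Fp[T]/(T^k)$.
Let $D_1=\Hom(C/TC,\Fp)$, and let $D_1^j$ consist of the $\Delta$-equivariant maps to $\Fp(j)$.
Let $D_k\subseteq D_1$ be the image of $\Hom_G(C,R_k)$ under reduction modulo $T$.
Decomposing $C$ shows that $D_k$ is the annihilator of $C[T^{k-1}]$ in $D_1$, and that $\dim D_k^j=d_k^j$.

Let $E_1$ be the $\Fp$-space with basis the primes of $K$ ramified in $L$, modulo $\mathbf 1=\sum_{\fq\mid N}\fq$.
Let $E_1^j$ be its $\chi^{1-j}$-eigenspace.
An element of $E_1^j$ has a representative $y$ with
\begin{equation}\label{weight}
y_{\delta u}=\chi(\delta)^{j-1}y_u
\end{equation}
for all labels $u$.
Sending each ramified prime to the class of the prime above it defines $\iota:E_1\to C[T]$.
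This is well defined because $\mathbf 1$ goes to $(N^{1/p})$.

Put $E_k=\iota^{-1}(T^{k-1}C)$.
For $x\in D_k$ and $y\in E_k$, choose $f\in\Hom_G(C,R_k)$ lifting $x$, and define
\[
f(\iota y)=P_k(x,y)\,T^{k-1}.
\]
Equivalently, $P_k(x,y)=x(c)$ for any $c$ with $T^{k-1}c=\iota y$.
Comparing eigenspaces shows that $P_k(D_k^j,E_k^{j'})=0$ unless $j+j'+k\equiv2$.
The right kernel of $P_k$ is $E_{k+1}$, because $C/T^kC$ embeds in a power of $R_k$.
The left kernel contains $D_{k+1}$.

Let $k\leq p-1$.
Call a cocycle $\phi:G_K\to R_k$ \emph{admissible} if its restriction to $G_L$ is everywhere unramified.
By class field theory this restriction is an element $f\in\Hom_G(C,R_k)$.
Every $f$ arises in this way, because an inertia group at a prime dividing $N$ splits the extension of $G$ by $C$.
The cocycles giving $f=0$ are the $R_k$-multiples of
\[
\kappa(g)=1+\sigma+\dots+\sigma^{b(g)-1}.
\]
For a label $u$, the element $\Fr_u\tau_u^{-b(\Fr_u)}$ is a Frobenius of $L$.
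Hence
\begin{equation}\label{frob}
f(\iota u)=\phi(\Fr_u)-\kappa(\Fr_u)\phi(\tau_u).
\end{equation}

Taking $k=1$, each $x\in D_1$ extends to a character $b_\alpha$ of $G_K$, uniquely up to multiples of $b$.
Define $\rho:D_1\to E_1$ by
\[
\rho(x)=\sum_u b_\alpha(\tau_u)\,u=\sum_{\fq\mid N}v_\fq(\alpha)\,\fq.
\]
If $x\in D_1^j$, then $\alpha$ can be taken in the $\chi^{1-j}$-eigenspace, so $\rho$ is graded.
Its kernel comes from characters unramified outside $\fp$ and has dimension $O(1)$.

\begin{prop}\label{symmetry}
We have $\rho(D_k)\subseteq E_k$ for $k\leq p-1$.
If $k\leq p-2$ and $x,x'\in D_k$, then
\[
P_k(x,\rho x')=(-1)^{k-1}P_k(x',\rho x).
\]
\end{prop}

\begin{proof}
Let $k\leq p-2$, and let $\phi,\phi'$ be admissible cocycles giving $f,f'$ and $x,x'$.
Denote by a bar the involution $T\mapsto-T$.
Multiplication in $R_k$ gives a class $\phi\cup\bar\phi'\in H^2(G_K,\Fp)\otimes R_k$, whose local invariants sum to zero.
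They vanish at the places unramified in $L$.

\emph{Claim:} $\kappa\cup\bar\kappa$ is a coboundary.

\emph{Justification:}
The equation $\sigma^{-a}-1+aT=(\sigma-1)(\sigma^{-1}-1)c(a)$ determines $c(a)$ modulo $T^{p-2}$, and hence in $R_k$.
After multiplication by $(\sigma-1)(\sigma^{-1}-1)$, both $c(a)+c(a')-c(a+a')$ and $(\kappa\cup\bar\kappa)(\sigma^a,\sigma^{a'})$ become $(1-\sigma^{-a})(\sigma^{-a'}-1)$.
So they agree in $R_k$, and the claim follows.

Let $\fl$ be a ramified prime, and let $\xi$ be the unramified character of $G_{K_\fl}$ taking Frobenius to $1$.
Locally $\phi=a\kappa+f(\iota\fl)\xi$ and $\phi'=a'\kappa+f'(\iota\fl)\xi$ with $a,a'\in R_k$.
The values $f(\iota\fl)$ and $f'(\iota\fl)$ lie in $\Fp T^{k-1}$.
Now $\kappa\equiv b\pmod T$, $\xi\cup\xi=0$, and $\inv_\fl(b\cup\xi)=v_\fl(N)$.
So the invariant at $\fp$ is zero, and at $\fl\mid N$ it is $(-1)^{k-1}af'(\iota\fl)-a'f(\iota\fl)$.
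Summing gives
\[
f(\iota\rho x')=(-1)^{k-1}f'(\iota\rho x).
\]
If $f'$ lifts to $R_{k+1}$, the right side vanishes for every $f$.
Hence $\rho(D_{k+1})\subseteq E_{k+1}$, and both assertions follow.
\end{proof}

\subsection{Consequences of condition (H)}
Let $Z'\subseteq E_1$ be spanned by the ramified primes dividing $pN_{\rm sm}$, and put $Z=\rho^{-1}(Z')$.
Both spaces are graded and have dimension $O(\sqrt r)$.

\begin{prop}\label{consequences}
Assume \textup{(H)}.
\begin{enumerate}[\textup{(}i\textup{)}]
\item $Z\cap D_2=0$, $Z'\cap E_2=0$ and $D_p=0$. In particular, $\rho$ is injective on $D_2$.
\item For $k\leq p-2$, the left kernel of $P_k$ equals $D_{k+1}$.
\item The equalities \eqref{genus} hold.
\end{enumerate}
\end{prop}

\begin{proof}
The local norms from $L$ at $\fq\mid N$ form the group $N^\ZZ K_\fq^{\times p}$.
So (H) implies that an element of $\Norm_{L/K}(L^\times)$ is a $p$-th power as soon as its valuations outside $pN_{\rm sm}$ are divisible by $p$.

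(i) An element of $Z\cap D_2$ extends to a character $b_\alpha$ unramified outside $pN_{\rm sm}$.
It kills $\iota(E_1)$, so by \eqref{frob} this character is trivial at the primes dividing $N/N_{\rm sm}$.
By (H) it is zero.

An element of $Z'\cap E_2$ is represented by a product of ramified primes above $pN_{\rm sm}$ which has the form $\fa^{\sigma-1}\fb^p(\beta)$.
Then $\Norm\beta$ is a $p$-th power, so all exponents in this product are divisible by $p$.

An element of $D_p$ kills $C[T^{p-1}]$, which contains the kernel of the norm $C\to\Cl(K)\otimes\Fp$.
It therefore comes from an unramified character of $K$, and lies in $Z\cap D_2$.

(ii) \emph{Claim:} $C[T]\subseteq\iota(E_1)+T^{p-2}C$.

\emph{Justification:}
Suppose that $\fa^{\sigma-1}=\fb^p(\beta)$.
Then $\Norm\beta=\gamma^p$ with $\gamma\in K^\times$, and $\Norm\fb=(\gamma)^{-1}$.
In $\ZZ[G]$ write $p=\sum_a\sigma^a+(\sigma-1)\theta$.
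The image of $\theta$ in $\Fp[G]$ is divisible by $T^{p-2}$.
We get $(\fa\fb^{-\theta})^{\sigma-1}=(\beta/\gamma)$, where $\beta/\gamma$ has norm $1$.
By Hilbert's Theorem~90, the class of $\fa\fb^{-\theta}$ contains a $G$-invariant ideal.
Such an ideal is a product of ramified primes and an ideal of $K$.
Since $L/K$ is ramified, every ideal class of $K$ is a norm, so its image in $C$ lies in $T^{p-1}C$.
The claim follows.

Now let $x$ be in the left kernel of $P_k$, with lift $f$.
As $k\leq p-2$, the claim shows that $f$ kills $C[T]\cap T^{k-1}C$.
So $x$ kills $C[T^k]$, which means that $x\in D_{k+1}$.

(iii) The admissible characters of weight $j$ form a Selmer group in $H^1(G_\QQ,\Fp(j))$.
There is no condition at $q\mid N$, and the condition away from $pN$ is the unramified one.
The condition $\mathcal L_p$ is the weight $j$ part of the span of $b$ and the unramified character.
The dual Selmer group vanishes by (H).
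The Greenberg--Wiles formula \cite[Theorem~8.7.9]{NSW} therefore gives the dimension as
\[
h^0(G_\QQ,\Fp(j))-h^0(G_\QQ,\Fp(1-j))+\sum_v\bigl(\dim\mathcal L_v-h^0(G_{\QQ_v},\Fp(j))\bigr).
\]
Each $q\mid N$ contributes $1$ to the sum.
The prime $p$ contributes $1-t$ if $j=1$, and $0$ otherwise.
The real place contributes $-1$ if $j$ is even, and $0$ otherwise.
To obtain $D_1^j$ we divide by the line spanned by $b$ when $j=1$.
This gives \eqref{genus}.
\end{proof}

\section{Cancellation in the Artin pairings via Fox derivatives}\label{sec: fox}

The goal of this section is Proposition~\ref{main estimate}.
Fix a box and an integer $1\leq k\leq p-2$.
Fix distinct large indices $i_0,\dots,i_k$ with
\begin{equation}\label{far}
\lambda_{i_k}\geq\lambda_{i_a}+h\qquad(0\leq a<k).
\end{equation}
Only $\fq_{i_0},\dots,\fq_{i_k}$ vary in this section.
The other $\fq_i$ are fixed arbitrarily, and all bounds are uniform in them.

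\subsection{One presentation for all radicands}
Let $S$ be the set of primes of $K$ above $\bigcup X_i$.
Let $\Gamma$ be the Galois group of the maximal pro-$p$ extension of $K$ unramified outside $S\cup\{\fp\}$.
We first choose the elements $\tau_\fq,\Fr_\fq\in\Gamma$ with some care.

A \emph{face} $z$ is a choice of two values $\fq_{i_a},\fq'_{i_a}$ of different norms for each $a<k$.
A \emph{cube} is such a choice for each $a\leq k$.
By Lemma~\ref{cheb}, independent random choices have different norms with negligible exceptions.
Let $M_z$ be the compositum of all Galois $p$-extensions of $K$ of degree at most $p^{2^k}$ that are unramified away from $p$ and the rational primes below $z$.
It is Galois over $\QQ$, and its degree is bounded.
Fix lifts $\tilde\delta\in G_\QQ$ of the elements of $\Delta$.
Let $\pi_z$ be the law of
\[
\bigl(\gamma_\delta\tilde\delta\, g\,\tilde\delta^{-1}\gamma_\delta^{-1}\bigr)_{\delta\in\Delta},
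\]
where $g$ and the $\gamma_\delta$ are independent and uniform in $\Gal(M_z/K)$.

\begin{Lemma}\label{choice}
The pairs $(\tau_\fq,\Fr_\fq)$ can be chosen so that, on average over $z$, the law of $(\Fr_{\delta\fq_{i_k}}|_{M_z})_{\delta\in\Delta}$ has negligible total variation distance from $\pi_z$.
\end{Lemma}

\begin{proof}
Conjugate the pairs by independent Haar-random elements of $\Gamma$.
Fix $z$, and consider the frequency of a given tuple as $\fq_{i_k}$ varies.
By Lemma~\ref{cheb}, its expectation differs negligibly from its mass under $\pi_z$.
Its variance is $O(|X_{i_k}|^{-1})$.
The expected distance is thus negligible for each $z$, so some choice makes its average over $z$ negligible.
\end{proof}

Fix such a choice.
The quotient of $\Gamma$ by the normal closure of the $\tau_\fq$ is finitely generated and independent of $S$.
So $\Gamma$ is a quotient of the free pro-$p$ group $\cF$ on the $\tau_\fq$ and $d=O(1)$ further generators $g_1,\dots,g_d$.
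Lift each $\Fr_\fq$ to $\cF$.

\begin{Lemma}\label{presentation}
The kernel of $\cF\to\Gamma$ is normally generated by the words $\Fr_\fq\tau_\fq\Fr_\fq^{-1}\tau_\fq^{-q}$ for $\fq\in S$, together with $O(1)$ further words.
\end{Lemma}

\begin{proof}
This is the argument of H.~Koch \cite[Chapter~11]{Koch}.
Let $\Gamma'$ be the quotient of $\cF$ by the displayed words, and let $\mathcal R=\ker(\Gamma'\to\Gamma)$.
With coefficients in $\Fp$ there is an exact sequence
\[
0\to H^1(\Gamma)\to H^1(\Gamma')\to H^1(\mathcal R)^{\Gamma'}\to H^2(\Gamma)\to H^2(\Gamma').
\]
We have $\dim H^1(\Gamma')=|S|+d$, while $\dim H^1(\Gamma)\geq|S|$ by Kummer theory.
A class in the kernel of the last map is locally trivial at every $\fq\in S$.
The group $H^2(\Gamma)$ embeds in $H^2(G_{K,S\cup\{\fp\}},\mu_p)$.
In the latter group, the everywhere locally trivial classes form a quotient of $\Cl(K)\otimes\Fp$ \cite[Proposition~8.3.11]{NSW}.
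So that kernel has dimension at most $1+\rk_p(\Cl(K))$.
Hence $\dim H^1(\mathcal R)^{\Gamma'}=O(1)$, as required.
\end{proof}

Let $\Gamma_\fp$ be the maximal pro-$p$ quotient of $G_{K_\fp}$.
We call the following $O(1)$ elements of $\cF$ the \emph{fixed words}:
\begin{itemize}
\item $g_1,\dots,g_d$, and the further relators of Lemma~\ref{presentation};
\item lifts of the images of a set of generators of $\Gamma_\fp$;
\item for each of the two possible completions of $L$ above $\fp$, lifts of the images of a Frobenius of that completion and of finitely many elements which normally generate its inertia group in $\Gamma_\fp$.
\end{itemize}

Let $\bar\cF$ be the maximal elementary abelian quotient of $\cF$.
For a free generator $s$, let $\partial_s:\cF\to\Fp[\bar\cF]$ be the cocycle equal to $1$ on $s$ and to $0$ on the other generators.
If $\partial_s(w)=\sum_an_a[a]$ and $\beta_1,\dots,\beta_m\in\Hom(\cF,\Fp)$, put
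\[
\mu(w,s;\beta_1,\dots,\beta_m)=\sum_an_a\beta_1(a)\cdots\beta_m(a).
\]
This is symmetric and multilinear in the $\beta_i$.
Any cocycle $\phi:\cF\to R_k$ for the action $\sigma^b$ satisfies
\begin{equation}\label{fox}
\phi(w)=\sum_s\phi(s)\sum_{m<k}\mu(w,s;\underbrace{b,\dots,b}_{m})\frac{T^m}{m!},\qquad b=\sum_{i=1}^r b_{N_i}.
\end{equation}

\begin{definition}
A \emph{coordinate} is a function of $(\fq_{i_0},\dots,\fq_{i_k})$ of one of the forms
\[
b_{N_i}(w),\qquad \mu(w,s;b_{N_{n_1}},\dots,b_{N_{n_m}})\quad(0\leq m<k).
\]
Here $w$ is a fixed word or $\Fr_v$ for a label $v$, and $s$ is one of $g_1,\dots,g_d$ or $\tau_u$ for a label $u$.
A coordinate is \emph{short} if at least one of $i_0,\dots,i_k$ does not occur among the indices in its expression, including those in its labels.
A \emph{cell} is a common level set of all short coordinates.
\end{definition}

There are $\exp(r^{O(1)})$ cells.
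The indicator of a cell is a product of functions each of which omits a variable.
For labels $u,v$, abbreviate
\[
[u,v]=\mu(\Fr_v,\tau_u;b_{N_{i_1}},\dots,b_{N_{i_{k-1}}}).
\]
In the rest of this section, sums over $u,v$ run over labels $u$ of index $i_0$ and $v$ of index $i_k$.

We describe an admissible cocycle by the vector of its values on $g_1,\dots,g_d$ and on the inertia generators attached to the labels.
We describe elements of $E_1$ by their coefficients on the labels and on $\fp$.
This allows us to compare different radicands.

\begin{Lemma}\label{shape}
On a cell, $t$, $\rho$, and the spaces $D_m,E_m$ for $m\leq k$ are constant.
Let $x\in D_k$ and $y\in E_k$, and fix representatives $(x_u)$ of $\rho x$ and $(y_u)$ of $y$.
\begin{enumerate}[\textup{(}i\textup{)}]
\item If $k=1$, then $P_1(x,y)-\sum_{u,v}(x_u-x_v)\bigl(y_v[u,v]-y_u[v,u]\bigr)$ is constant on the cell.
\item If $k\geq2$ and both representatives vanish on all labels of index $i_1,\dots,i_{k-1}$, then $P_k(x,y)-\sum_{u,v}\bigl(x_uy_v[u,v]+x_vy_u[v,u]\bigr)$ is constant on the cell.
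\end{enumerate}
\end{Lemma}

\begin{proof}
The restriction of $b$ to $\Gamma_\fp$ is constant on the cell, and hence so is $t$.

A vector of values in $R_k$ defines a cocycle $\phi$ on $\cF$, with $\phi(\tau_\fq)=0$ for $\fq\nmid N$.
The tame relations at $\fq\nmid N$ then hold automatically.
Let $\Lambda_u$ be the right side of \eqref{frob}.
The image of $\tau_u$ in $R_k\rtimes G$ has order $p$, so the tame relation at $u$ says that $T\Lambda_u=0$.
Thus $\phi$ descends to an admissible cocycle if and only if all $T\Lambda_u$ vanish and $\phi$ kills certain fixed words.
These are the further relators and the words generating the inertia group of $L$ above $\fp$.

Expand by \eqref{fox}.
If $w$ is a fixed word, each coordinate in $\phi(w)$ has at most $k$ indices and is short.
The same is true of each coordinate in $\Lambda_u$ modulo $T^{k-1}$; note that $b_{N_i}(\Fr_u)$ is short when $k\geq2$.
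So the set of admissible vectors is constant, as are the corresponding maps $f\circ\iota$ modulo $T^{k-1}$.
The same argument applies to $R_m$ for $m<k$.
This proves the first assertion.

Choose an admissible vector lifting $x$.
After adding a multiple of $\kappa$, we may assume $\phi(\tau_u)\equiv x_u\pmod T$.
The contribution of $\fp$ to $P_k(x,y)$ is constant, since it is read off from a fixed word.
The remaining contribution is the coefficient of $T^{k-1}$ in $\sum y_v\Lambda_v$, the sum being over all labels.

If $k\geq2$, a coordinate occurring there is short unless $w$, $s$ and the $k-1$ characters use each of $i_0,\dots,i_k$ exactly once.
By the vanishing hypothesis, only the terms in which $w$ and $s$ use $i_0$ and $i_k$ survive.
The $(k-1)!$ orderings of the characters cancel the denominator in \eqref{fox}, which gives (ii).

If $k=1$, then $\Lambda_v=\sum_s(\phi(s)-x_vb(s))\mu(\Fr_v,s)$, which gives (i).
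\end{proof}

\subsection{Sums over cubes}
Let $Y$ be a cell.
Let $Y_0$ be the set of $(\fq_{i_0},\dots,\fq_{i_{k-1}})$ at which every coordinate not involving $i_k$ takes the same value as on $Y$.
Put $B=\Fp[\epsilon_1,\dots,\epsilon_{k-1}]/(\epsilon_1^2,\dots,\epsilon_{k-1}^2)$.
The \emph{top coefficient} of an element of $B$ is its coefficient of $\epsilon_1\cdots\epsilon_{k-1}$.
Given a face, set
\[
\beta_a=b_{N_{i_a}}-b_{N'_{i_a}},\qquad \Psi=\prod_{a=1}^{k-1}(1+\epsilon_a\beta_a):\Gamma\to B^\times.
\]
For $u=(i_0,\delta)$, write $u'$ for the corresponding prime $\delta\fq'_{i_0}$.
Let $\phi_u:\cF\to B$ be the cocycle for $\Psi$ with $\phi_u(\tau_u)=1$, $\phi_u(\tau_{u'})=-1$, and value $0$ on the other generators.
Then
\begin{equation}\label{fox cube}
\phi_u(w)=\sum_{I\subseteq\{1,\dots,k-1\}}\Bigl(\mu\bigl(w,\tau_u;(\beta_a)_{a\in I}\bigr)-\mu\bigl(w,\tau_{u'};(\beta_a)_{a\in I}\bigr)\Bigr)\prod_{a\in I}\epsilon_a.
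\end{equation}
In particular, the top coefficient of $\phi_u(\Fr_v)$ is the alternating sum of $[u,v]$ over the face.

\begin{Lemma}\label{descent}
Suppose that all vertices of the face $z$ lie in $Y_0$.
Then $\phi_u$ descends to $\Gal(M_z/K)$ and vanishes on $\Gamma_\fp$.
For $1\leq a<k$ and $\fl\mid N_{i_a}N'_{i_a}$, it maps the decomposition group at $\fl$ into $\epsilon_aB$.
\end{Lemma}

\begin{proof}
If $w$ is a fixed word, each coefficient in \eqref{fox cube} is an alternating sum of values of a coordinate which is constant on $Y_0$.
So $\phi_u(w)=0$.
This deals with $\Gamma_\fp$ and with the further relators.
We check the tame relation at each $\fl\in S$ in the group $B\rtimes B^\times$.
The image of $\tau_\fl$ has order dividing $p$, so we must show that it commutes with the image of $\Fr_\fl$.

\underline{Case 1: $\fl\mid N_{i_0}N'_{i_0}$.}
The coordinates $b_{N_{i_a}}(\Fr_\fl)$ are constant on $Y_0$.
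So $\Psi$ is trivial on both $\tau_\fl$ and $\Fr_\fl$, and their images commute.

\underline{Case 2: $\fl\mid N_{i_a}N'_{i_a}$ with $1\leq a<k$.}
The image of $\tau_\fl$ is $(0,1\pm\epsilon_a)$.
In $\phi_u(\Fr_\fl)$, the coefficients with $a\notin I$ are again alternating sums of constants.
So $\phi_u(\Fr_\fl)\in\epsilon_aB$.
Since $\epsilon_a^2=0$, the images commute.

\underline{Case 3: any other $\fl$.}
The image of $\tau_\fl$ is trivial.

Thus $(\phi_u,\Psi)$ is a homomorphism on $\Gamma$.
Its image has order at most $p^{2^k}$, and it is unramified away from $p$ and the primes below $z$.
So it factors through $\Gal(M_z/K)$.
\end{proof}

\begin{Lemma}\label{cube reciprocity}
Over a cube with all vertices in $Y$, the alternating sum of $[u,v]-(-1)^{k-1}[v,u]$ is zero.
\end{Lemma}

\begin{proof}
Define $\phi'_v$ in the same way as $\phi_u$, with $i_k$ in place of $i_0$ and $\Psi^{-1}$ in place of $\Psi$.
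The proof of Lemma~\ref{descent} shows that $\phi_v'$ descends to $\Gamma$ and has the same local properties.
Consider $\phi_u\cup\phi'_v\in H^2(G_K,\Fp)\otimes B$.

This class vanishes at $\fp$.
It vanishes above $N_{i_a}N'_{i_a}$ for $1\leq a<k$, because $\epsilon_a^2=0$.
Above $N_{i_0}N'_{i_0}N_{i_k}N'_{i_k}$ the character $\Psi$ is locally trivial, so \eqref{tame} applies.
At all other primes everything is unramified.
Global reciprocity therefore gives
\[
\phi'_v(\Fr_u)-\phi'_v(\Fr_{u'})=\phi_u(\Fr_v)-\phi_u(\Fr_{v'}).
\]
Now compare top coefficients.
Replacing $\Psi$ by $\Psi^{-1}$ changes the sign of each $\epsilon_a$, which accounts for the factor $(-1)^{k-1}$.
\end{proof}

\begin{prop}\label{main estimate}
Let $c_{uv},c'_{uv}\in\Fp$, and put $c''=c+(-1)^{k-1}c'$.
Suppose that $c''\neq0$ and that $c''_{\delta u,\delta v}=\chi(\delta)^{-k}c''_{uv}$ for all $\delta\in\Delta$.
Then for every cell $Y$, the mean
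\[
\EE\Bigl[1_Y\cdot e\Bigl(\sum_{u,v}c_{uv}[u,v]+c'_{uv}[v,u]\Bigr)\Bigr]
\]
is negligible.
\end{prop}

\begin{proof}
Apply Cauchy--Schwarz once in each of the $k+1$ variables.
The $2^{k+1}$-th power of the absolute value of the mean is then bounded, up to a negligible error, by an average over cubes.
Only cubes with all vertices in $Y$ contribute, and each contributes $e(\cdot)$ of the alternating sum of the phase.
By Lemma~\ref{cube reciprocity}, we may replace the phase by $\Theta=\sum c''_{uv}[u,v]$.

Restore the negligible set of choices with equal norms, and fix the primed variables.
The average over the unprimed variables has the form
\[
\EE\Bigl[e(\Theta)\,H(\fq_{i_0},\dots,\fq_{i_{k-1}})\prod_{a<k}H_a\Bigr],
\]
where $|H|\leq1_{Y_0}$, $|H_a|\leq1$, and $H_a$ does not depend on $\fq_{i_a}$.
Apply Cauchy--Schwarz once in each of $\fq_{i_0},\dots,\fq_{i_{k-1}}$.
This removes every $H_a$.
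Up to a negligible error, the $2^k$-th power of the absolute value is at most
\[
\EE_z\Bigl[1_{z\subseteq Y_0}\cdot\Bigl|\EE_{\fq_{i_k}}\,e\Bigl(\sum_{\delta\in\Delta}\Phi_\delta(\Fr_{\delta\fq_{i_k}})\Bigr)\Bigr|\Bigr].
\]
Here $v_0=(i_k,1)$, and $\Phi_\delta$ is the top coefficient of $\sum_uc''_{u,\delta v_0}\phi_u$.
By Lemma~\ref{descent}, $\Phi_\delta$ is a function on $\Gal(M_z/K)$.
In view of Lemma~\ref{choice}, the following claim completes the proof.

\emph{Claim:} The function $(w_\delta)_\delta\mapsto e\bigl(\sum_\delta\Phi_\delta(w_\delta)\bigr)$ has mean zero under $\pi_z$.

\emph{Justification:}
Choose $u_0$ with $c''_{u_0v_0}\neq0$.
Define $\omega_0=\tau_{u_0}$ and $\omega_a=\tau_{\fq_{i_a}}\omega_{a-1}\tau_{\fq_{i_a}}^{-1}\omega_{a-1}^{-1}$, and put $\omega=\omega_{k-1}$.
Conjugation by $\gamma_\delta\tilde\delta$ takes $\tau_\fq$ to a conjugate of a power of $\tau_{\delta\fq}$, with exponent congruent to $\chi(\delta)$ modulo $p$.
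In $B\rtimes B^\times$, the commutator of $(*,\psi)$ with $(m,1)$ is $((\psi-1)m,1)$.
So on the conjugate of $\omega$ by $\gamma_\delta\tilde\delta$, the character $\Psi$ is trivial.
The cocycle $\phi_u$ equals $\chi(\delta)^k\epsilon_1\cdots\epsilon_{k-1}$ there if $u=\delta u_0$, and $0$ otherwise.

Replacing $g$ by $\omega g$ in the definition of $\pi_z$ thus adds
\[
\sum_\delta\chi(\delta)^kc''_{\delta u_0,\delta v_0}=-c''_{u_0v_0}\neq0
\]
to the phase.
This substitution preserves the uniform law of $g$, so the mean is zero.
\end{proof}

\section{\texorpdfstring{The distribution of the $p$-rank}{The distribution of the p-rank}}\label{sec: dist}

By Lemma~\ref{boxes}, Theorem~\ref{thmA} follows from the next statement.

\begin{Th}\label{box theorem}
In a box, \eqref{genus} holds and $D_p=0$ with probability $1-o(1)$.
The law of $\bigl(t,(d_k^j)_{2\leq k\leq p-1,\,j}\bigr)$ is within $o(1)$ of $\nu$ in total variation.
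\end{Th}

The first assertion and step (1) of the model follow from Lemma~\ref{H} and Proposition~\ref{consequences}.
We now treat steps (2) and (3).

\subsection{The first pairing}
Let $\Omega$ be the set of labels of large index.
Then $\bar E=E_1/Z'$ equals $\Fp^\Omega/\langle\mathbf 1\rangle$, and $\rho$ embeds $D_1/Z$ in it.
Define
\begin{align*}
W&=\text{the image in $\bar E$ of }\{x\in D_1:P_1(x,Z')=0\},\\
W'&=\text{the image in $\bar E$ of }\{y\in E_1:P_1(Z,y)=0\}.
\end{align*}
By Proposition~\ref{symmetry}, $W\subseteq W'$, and $P_1$ induces a $1$-pairing $\bar P$ on $W\times W'$.

Suppose that (H) holds.
Proposition~\ref{consequences}(i) and (ii) show that $D_2$ and $E_2$ map isomorphically onto the left and right kernels of $\bar P$.
Indeed, if $x$ kills every $y$ with $P_1(Z,y)=0$, then $x\in Z+D_2$, and likewise on the other side.
Hence $\dim W^j-\dim W'^{\,1-j}=\dim D_1^j-\dim E_1^{1-j}$ for all $j$.
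Each $E_1^j$ has dimension $r$, except that $\dim E_1^1=r-t$.
So \eqref{genus} gives, for $j\in J$,
\begin{equation}\label{index}
\dim W^j-\dim W'^{\,1-j}=t_j,\qquad \dim W'^{\,j}-\dim W^{1-j}=1+t_j.
\end{equation}
All these spaces have dimension $r-O(\sqrt r)$.
By \eqref{index}, one of the inclusions $W^j\subseteq W'^{\,j}$ and $W^{1-j}\subseteq W'^{\,1-j}$ is an equality, and the other has codimension one.

There are $\exp(O(r^2))$ possible triples $(t,W,W')$.
At a total cost of $o(1)$, we discard those of probability less than $e^{-r^3}$ and those which never occur together with (H).
\emph{For the rest of this subsection we condition on one of the remaining triples.}

A tensor $\xi=\sum x\otimes y\in\bigoplus_jW^j\otimes W'^{\,1-j}$ defines a linear functional on $1$-pairings.
This functional determines, and is determined by, the symmetric tensor $\xi^+=\xi+\xi^{\sf T}$.
For $u,v\in\Omega$ put
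\[
Q_\xi(u,v)=\sum(x_u-x_v)(y_u-y_v).
\]
Call $\xi$ \emph{local} if $Q_\xi(u,v)=0$ whenever the indices $i,i'$ of $u,v$ satisfy $|\lambda_i-\lambda_{i'}|\geq h$.

\begin{Lemma}\label{fourier}
If $\xi$ is not local, the conditional mean of $e(\bar P(\xi))$ is negligible.
For $m\geq1$, there are at most $p^{O(m\sqrt r)}$ tensors $\xi^+$ of rank at most $m$ with $\xi$ local.
\end{Lemma}

\begin{proof}
Choose $i_0,i_1$ satisfying \eqref{far} such that $Q_\xi$ is non-zero at some pair of labels with these indices.
Fix the other primes, and apply Section~\ref{sec: fox} with $k=1$.
The sum in Lemma~\ref{shape}(i) vanishes if $x\in Z$, and also if $y$ is supported on the primes dividing $pN_{\rm sm}$.
So $(t,W,W')$ is constant on cells.
On each cell in the conditioning event, $\bar P(\xi)$ is a constant plus a phase as in Proposition~\ref{main estimate}, with $c''=-Q_\xi$.
The weight condition follows from \eqref{weight}.
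Summing over cells and dividing by the probability of the event proves the first assertion.

By polarization, $Q_\xi$ determines $\xi^+$.
If $\xi^+$ has rank at most $m$, then $Q_\xi$ is a symmetric matrix of rank at most $m+2$.
A symmetric matrix is determined by a maximal independent set of its rows, together with their positions.
If $\xi$ is local, each row is supported in a prescribed set of $O(\sqrt r)$ columns.
The count follows.
\end{proof}

\begin{prop}\label{first}
The graded dimensions of the two kernels of $\bar P$ have the law of step \textup{(2)} of the model, up to $o(1)$ in total variation.
\end{prop}

\begin{proof}
Average the law of $\bar P$ over the graded automorphisms of $W'$ which preserve $W$.
This does not change the law of the dimensions.

\emph{Claim:} The averaged law is within $o(1)$ of the uniform law on $1$-pairings.

\emph{Justification:}
Let $\mathcal O$ be an orbit of tensors $\xi^+$ of rank $m\geq1$, and let $n(\mathcal O)$ be its number of local elements.
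By Lemma~\ref{fourier}, the Fourier coefficients of the averaged law on $\mathcal O$ are at most $n(\mathcal O)/|\mathcal O|$ in absolute value, up to a negligible error.
For some $j\in J$, the component of $\xi^+$ in $W'^{\,j}\otimes W'^{\,1-j}$ has rank at least $m/(p-1)$.
Our group contains the full general linear group of one of these two factors, and that factor has dimension at least $r/2$.
Hence $|\mathcal O|\geq\frac12p^{mr/2p}$.
Up to a negligible error, the sum of the squared absolute values of the non-trivial Fourier coefficients is
\[
\ll\sum_{\mathcal O}\frac{n(\mathcal O)^2}{|\mathcal O|}\ll\sum_{m\geq1}p^{O(m\sqrt r)-mr/2p}=o(1).
\]
Parseval's identity and Cauchy--Schwarz give the claim.

Now consider a uniform $1$-pairing.
Its parts belonging to different $j\in J$ are independent.
By \eqref{index}, its restriction to $W^j\times W'^{\,1-j}$ is a uniform $(n+t_j)\times n$ matrix, where $n\to\infty$.
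The dimension $a_j$ of the right kernel $U$ of this matrix therefore has the classical limiting law stated in step (2).

Let $a'_j$ be the dimension of the left kernel in degree $1-j$.
If $W^j=W'^{\,j}$, this kernel is the intersection of the uniformly distributed subspace $U$ with the hyperplane $W^{1-j}$.
If $W^{1-j}=W'^{\,1-j}$, it is cut out of $U$ by one independent uniform linear form.
In both cases $a'_j=a_j$ with limiting probability $p^{-a_j}$, and $a'_j=a_j-1$ otherwise.
The other two dimensions are determined by \eqref{index}.
\end{proof}

To treat the higher pairings we also need to know how the kernel sits in $\bar E$.
Call the first third of the large indices \emph{low} and the last third \emph{high}.
For large $r$, condition (b) gives $\lambda_{i'}\geq\lambda_i+h$ whenever $i$ is low and $i'$ is high.
Call homogeneous vectors $y^1,\dots,y^m\in\Fp^\Omega$ \emph{spread} if the map
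\[
i\longmapsto\bigl(y^1_{(i,1)},\dots,y^m_{(i,1)}\bigr)\in\Fp^m
\]
takes every value at least $p$ times on low indices and at least $p$ times on high indices.

\begin{Lemma}\label{spread}
With probability $1-o(1)$, the right kernel of $\bar P$ has a basis represented by a spread tuple.
\end{Lemma}

\begin{proof}
By Proposition~\ref{first}, it suffices to treat each fixed dimension $m\geq1$.
There are $O_m(p^{mr})$ homogeneous $m$-tuples.
By Chernoff's bound, the proportion of them which are not spread is $O_m(e^{-c_mr})$ for some $c_m>0$.

Fix a tuple of degrees $j_1,\dots,j_m$ representing independent elements of $W'$, and put $\Xi=\bigoplus_aW^{1-j_a}\otimes y^a$.
The probability that the tuple lies in the right kernel is
\[
|\Xi|^{-1}\sum_{\xi\in\Xi}\EE\,e(\bar P(\xi)).
\]
For $\xi\in\Xi$, the tensor $\xi^+$ has rank at most $2m$.
If $\xi^+=0$, then $\xi$ lies in the tensor square of the span of the $y^a$.
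So the map $\xi\mapsto\xi^+$ has fibres of size at most $p^{m^2}$.
By Lemma~\ref{fourier}, the probability is at most $p^{-mr+O_m(\sqrt r)}$.
Its sum over the tuples that are not spread is $o(1)$.
\end{proof}

\subsection{The higher pairings}
We now drop the conditioning on $(t,W,W')$.
Let $2\leq k\leq p-2$.
The \emph{history} at stage $k$ consists of $t$, the subspaces $\rho D_m\subseteq E_m$ of $E_1$ for $2\leq m\leq k$, and the information of whether $\rho$ is injective on $D_2$.
Call it \emph{good} if $\rho$ is injective on $D_2$, if $E_2\cap Z'=0$, and if the image of $E_2$ in $\bar E$ has a basis represented by a spread tuple.
The history is good with probability $1-o(1)$, by Lemma~\ref{H}, Proposition~\ref{consequences} and Lemma~\ref{spread}.
For a good history we identify $D_k$ with $\rho D_k$.
Then $P_k$ is a $k$-pairing by Proposition~\ref{symmetry}.

\begin{prop}\label{higher}
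Condition on a good history of probability at least $e^{-r^3}$.
Then the law of $P_k$ has negligible total variation distance from the uniform law on $k$-pairings on $D_k\times E_k$.
\end{prop}

\begin{proof}
Let $\xi=\sum x\otimes y\in\bigoplus_jD_k^j\otimes E_k^{2-k-j}$ define a non-zero functional on $k$-pairings.
There are $\exp(O(r^2))$ such tensors, so it suffices to show that $e(P_k(\xi))$ has negligible conditional mean.

Put $\xi''=\xi+(-1)^{k-1}\xi^{\sf T}$.
If $\xi''$ were zero, then $\xi$ would lie in $D_k\otimes D_k$, and every $k$-pairing $P$ would satisfy $P(\xi)=-P(\xi)$.
So $\xi''$ is a non-zero element of $E_2\otimes E_2$.

Choose representatives for the elements of $E_2$ by a graded linear section whose restriction to $\Omega$ is given by the spread tuple.
Every linear form on $E_2$ is then evaluation at some low label, and also at some high label.
So there are a low index $i_0$ and a high index $i_k$ such that $\xi''$ is non-zero at $((i_0,1),(i_k,1))$.
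There are also $k-1$ distinct low indices $i_1,\dots,i_{k-1}$ at which the spread tuple takes the value $0$.
They differ from $i_0$.
By \eqref{weight}, all our representatives vanish on every label with one of these $k-1$ indices.

Fix the other primes and apply Section~\ref{sec: fox}.
By Lemma~\ref{shape}, the history is constant on cells.
On each cell with the given history,
\[
P_k(\xi)=\text{constant}+\sum_{u,v}\bigl(\xi_{uv}[u,v]+\xi_{vu}[v,u]\bigr),\qquad \xi_{uv}=\sum x_uy_v.
\]
Proposition~\ref{main estimate} applies with $c''_{uv}=\xi''_{uv}$, and its weight condition again follows from \eqref{weight}.
Sum over the cells, average over the fixed primes, and divide by the probability of the history.
The result is negligible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{box theorem}]
Proposition~\ref{first} gives step (2) of the model.
There are $\exp(O(r^2))$ histories at each stage, so Proposition~\ref{higher} applies with probability $1-o(1)$.
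The right kernel of $P_k$ is $E_{k+1}$.
The left kernel is $D_{k+1}$ unless (H) fails, which has probability $o(1)$.
For a uniform $k$-pairing, the law of the graded dimensions of the kernels depends only on the graded dimensions of $D_k$ and $E_k$.
Induction on $k$ therefore gives step (3).
This proves Theorem~\ref{box theorem}, and with it Theorem~\ref{thmA}.
\end{proof}

\subsection{Explicit densities}

\begin{proof}[Proof of Theorem~\ref{thmB}]
By \eqref{genus} we have $\sum_jd_1^j=(p-1)(r-\frac12)-t$ and $d_1^0=r$.
So the main assertion follows from \eqref{ranks} and Theorem~\ref{thmA}.
The rest is a computation in the model.
When $t_j=0$, the pair $(a_j,a'_j)$ takes the values $(0,0)$, $(1,0)$, $(1,1)$ with probabilities
\begin{equation}\label{small values}
\eta_\infty,\qquad\frac{\eta_\infty}{p-1},\qquad\frac{\eta_\infty}{(p-1)^2}.
\end{equation}

(i) If $t=0$, the excess vanishes exactly when all $a_j=0$.
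This has probability $\eta_\infty^{(p-1)/2}$.
If $t=1$, we need all $a_j=0$, which has probability $\eta_\infty^{(p-1)/2}/\eta_1$.
We also need the line $D_2^0$ to pair non-trivially with the plane $E_2^0$, which has probability $\eta_1$.

(ii) Outside an event of probability $O(1/p)$, we have $t=0$ and every pair $(a_j,a'_j)$ is $(0,0)$ or $(1,0)$.
At the same cost we may assume that $a_j=0$ for $j\in J\cap\{0,\frac{p-1}2,p-2\}$.
By \eqref{small values}, the law of $\dim D_2$ is within $O(1/p)$ of the Poisson law of mean $\frac12$.
If $a_j=1$, then $-j\in J\setminus\{j\}$, and the line $D_2^j$ pairs trivially with the line $E_2^{-j}$ with probability $1/p$.
The expected number of such $j$ is bounded.
So $D_3=0$ with probability $1-O(1/p)$.

(iii) Here $t=0$ and $J=\{0,3\}$.
Suppose first that $\dim D_2=1$.
Then either $D_2=D_2^0=E_2^0$, or $D_2=D_2^3$ and $E_2^1=0$.
Each case has probability $\eta_\infty^2/4$.
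In both cases the $2$-pairing is zero, so the excess is never $1$.
The $3$-pairing is between $D_3^0$ and the line $E_3^3$, or between $D_3^3$ and the line $E_3^0$.
It is non-zero with probability $\frac45$, and then the excess is $2$.

Suppose next that $\dim D_2=2$.
The excess is $2$ exactly when $D_3=0$.
The same two obstructions rule this out unless $(a_0,a'_0)=(1,1)$ and $a_3=0$.
That case has probability $\eta_\infty^2/16$, and it gives $D_3=0$ with probability $(\frac45)^2$.
The total is
\[
\left(\tfrac12\cdot\tfrac45+\tfrac1{16}\cdot\tfrac{16}{25}\right)\eta_\infty^2=\tfrac{11}{25}\eta_\infty^2.\qedhere
\]
\end{proof}

\end{document}
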